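\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\Unif}{\mathrm{Unif}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\title[Sampling linear extensions in nearly quadratic time]
{Universal entropy decay for poset billiards and nearly quadratic sampling of
linear extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
  We show that an almost uniform linear extension of any partially ordered
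  set with $n$ elements can be sampled in time $O(n^2\log n)$. The best
  earlier bound known to us, of order $n^3\log n$, goes back to Bubley and
  Dyer, and any sampler must inspect of order $n^2$ pairs in the worst case.
  We also estimate the number of linear extensions in time $O(n^3\log n)$,
  against about $n^5$ before. The sampler follows a gas of harmonic
  oscillators in which comparable elements bounce off each other. Since this
  interaction is convex, the gas loses relative entropy at a rate that does
  not depend on the poset, and we find the optimal constant. This is a
  Newtonian version of the mechanism behind the universal cutoff of the
  Dyson--Ornstein--Uhlenbeck process. Since a bounce only exchanges two
  velocities, the motion can be computed exactly from an arrangement of $n$
  lines.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

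Let $P$ be a partially ordered set (poset) with elements $1,\ldots,n$, where
$n\geq2$, and with strict order $\prec$. A \emph{linear extension} of $P$ is
a list of its elements in which $a$ comes before $b$ whenever $a\prec b$. We
write $e(P)$ for the number of linear extensions and $\Unif_P$ for the uniform
law on them. Computing $e(P)$ exactly is $\#\mathrm{P}$-complete \cite{BW}.
Two questions remain: how fast can one sample from $\Unif_P$, and how fast can
one approximate $e(P)$?

These questions are among the oldest in the analysis of Markov chain Monte
Carlo. Polynomial time was first reached through the volume algorithm of Dyer,
Frieze and Kannan \cite{DFK}. Karzanov and Khachiyan \cite{KK} then proved
rapid mixing for the chain that transposes a random pair of adjacent elements
when they are incomparable. Bubley and Dyer \cite{BD} obtained the mixing time
$O(n^3\log n)$ for a weighted variant. Wilson \cite{Wilson} proved the same
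bound for the original chain and showed that its order is attained. Huber
\cite{Huber} gave an exact sampler with expected running time $O(n^3\log n)$.
Faster methods exist for special classes, such as posets of height two and
bounded degree \cite{Huber2}. To our knowledge, the exponent $3$ has not been
lowered for general posets.

For counting with relative error $\varepsilon$, these samplers give a running
time $\varepsilon^{-2}n^5$ up to logarithms \cite{BD,BGHP}, see \cite{TK} for
an overview. General volume algorithms such as \cite{CV,JLLV} also apply. They
use about $n^3$ membership tests or more, and a test costs between $n$ and
$n^2$ operations.

We lower the exponent of sampling to $2$, which is optimal, and that of
counting to $3$. Our starting point is the work of Boursier, Chafa\"\i{} and
Labb\'e \cite{BCL} on the Dyson--Ornstein--Uhlenbeck process. Their key idea
is that adding a convex, translation invariant repulsion to independent
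Gaussian particles does not change the optimal rate of entropy decay, which is
attained by the center of mass. A pointwise initial condition can be smeared
into a law of polynomial entropy, so that mixing takes a time of order
$\log n$, however strong the repulsion. We encode the poset as such a
repulsion, and we replace the diffusion by Newton's equations, whose solution
is much cheaper to compute.

\subsection{Distances and cost}

We use the total variation distance
$\|\nu-\mu\|_{\mathrm{TV}}=\sup_A|\nu(A)-\mu(A)|$, the relative entropy
$\Ent(\nu\mid\mu)=\int\log\frac{\dd\nu}{\dd\mu}\,\dd\nu$, and the quadratic
Wasserstein distance $\mathrm{W}_2$. The standard Gaussian law on $\R^n$ is
denoted by $\gamma$. The classical facts that we need are stated in Appendix
\ref{ap:facts}.

The poset is given by any directed acyclic graph whose transitive closure is
$\prec$, which we call the \emph{input graph}. For a target accuracy
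$\varepsilon\in(0,1)$, one unit of time pays for a memory access or an
arithmetic operation on numbers with $O(\log(n/\varepsilon))$ bits, or for
drawing a uniform or Gaussian variable to that precision. Exact real
arithmetic is not needed. The constants in all running times are absolute.

\subsection{The crossing chain and preview of main results}

Let $\sigma$ be a linear extension of $P$. One step of the \emph{crossing
chain} from $\sigma$ is as follows.
\begin{enumerate}
\item Draw independently $x\sim\gamma$, $v\sim\gamma$, and $\xi$ uniform on
  $[0,1]$. Set $y=\sqrt{1-\xi^2}\,x+\xi v$. For each $i$, draw the segment of
  the plane from $(0,x_i)$ to $(1,y_i)$.
\item Label the left ends of the segments, from bottom to top, by the list
  $\sigma$.
\item Move the labels along the segments from left to right. At each crossing,
  the two labels exchange segments if they are comparable in $P$, and keep
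  their segments otherwise.
\item Return the list of labels at the right ends, from bottom to top.
\end{enumerate}
Comparable labels never pass each other, so the result is a linear extension.
Let $Q$ be the transition matrix. A step involves at most $\binom n2$
crossings, and we will prove that
\[
  \Ent(\delta_\sigma Q^k\mid\Unif_P)\leq\Bigl(\frac23\Bigr)^k\log e(P)
\]
for every $P$, $\sigma$ and $k$. As $\log e(P)\leq n\log n$, a logarithmic
number of steps is enough.

\subsection{The poset billiard}
\label{ss:billiard}

Consider the open convex cone and the conditioned Gaussian law
\[
  K_P=\{x\in\R^n:x_a<x_b\text{ whenever }a\prec b\},
  \qquad
  \mu_P=\gamma(\,\cdot\mid K_P).
\]
If $x$ has distinct coordinates, let $\ord(x)$ be the list of the indices by
increasing coordinate. Each \emph{chamber} $C_\sigma=\{\ord=\sigma\}$ has
Gaussian measure $1/n!$, so $\ord$ maps $\mu_P$ to $\Unif_P$. When $P$ is a
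chain, $\mu_P$ is, up to scale, the limit as $\beta\to0^+$ of the beta Hermite
ensemble studied in \cite{BCL}.

Given $(x,v)\in K_P\times\R^n$, define the \emph{free curves}
\begin{equation}\label{eq:free}
  z_i(t)=x_i\cos t+v_i\sin t,\qquad 1\leq i\leq n.
\end{equation}
If $x_i\neq x_j$, then $z_i-z_j$ has exactly one zero in $(0,\pi)$, and this
zero is simple. We call $(x,v)$ \emph{generic} if the $x_i$ are distinct and
these $\binom n2$ zeros are distinct. Almost every $(x,v)$ is generic. In that
case, put the label $a$ on the curve $z_a$ at time $0$. When two curves meet
and carry comparable labels, let the labels exchange curves, and call this a
\emph{bounce}. Let $X^a_t$ be the position of the label $a$ at time $t$. We
call $X=(X_t)_{0\leq t<\pi}$ the \emph{poset billiard}. It solves
$\ddot X=-X$ inside $K_P$, and a bounce exchanges two velocities, which is the
elastic reflection on a wall of $K_P$.

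\subsection{Non-interacting benchmark and universal decay of entropy}

Suppose first that $P$ has no relations, that $X_0\sim\mathcal N(m,I_n)$, and
that the initial velocity has law $\gamma$ and is independent of $X_0$. Then
$X_t\sim\mathcal N(m\cos t,I_n)$, so the relative entropy is multiplied by
$\cos^2t$. The average of this factor against the probability density $\cos t$
on $[0,\pi/2]$ is $2/3$. Our first two results say that no convex interaction
and no initial law can do worse.

\begin{theorem}[Smooth convex interactions]\label{th:smooth}
  Let $U\in\mathcal C^\infty(\R^n)$ satisfy $I_n\leq\nabla^2U\leq\Lambda I_n$
  for some $\Lambda<\infty$, and let $\mu$ be the law with density
  proportional to $\mathrm e^{-U}$. Let $X$ solve $\ddot X=-\nabla U(X)$ with
  $(X_0,\dot X_0)\sim\nu\otimes\gamma$. Then
  \[
    \int_0^{\pi/2}\Ent(\Law(X_t)\mid\mu)\cos t\,\dd t
    \leq\frac23\,\Ent(\nu\mid\mu).
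  \]
\end{theorem}

The proof is in Section \ref{se:smooth}. The bound does not involve $\Lambda$,
and this lets us pass to hard walls.

\begin{theorem}[Universal decay for the poset billiard]\label{th:billiard}
  Let $P$ be a poset and let $\nu$ satisfy $\Ent(\nu\mid\mu_P)<\infty$. Let
  $X$ be the poset billiard started from $(x,v)\sim\nu\otimes\gamma$. Then
  \begin{equation}\label{eq:billiard}
    \int_0^{\pi/2}\Ent(\Law(X_t)\mid\mu_P)\cos t\,\dd t
    \leq\frac23\,\Ent(\nu\mid\mu_P).
  \end{equation}
  The constant is optimal for every $P$: equality holds when $\nu$ is a
  translate of $\mu_P$ along $(1,\ldots,1)$.
\end{theorem}

\begin{corollary}[Mixing of the crossing chain]\label{cor:chain}
  For every poset $P$ and every law $\eta$ on its linear extensions,
  $\Ent(\eta Q\mid\Unif_P)\leq\frac23\Ent(\eta\mid\Unif_P)$. In particular
  $\Unif_P$ is invariant, and for all $k\geq0$,
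  \[
    \max_\sigma\|\delta_\sigma Q^k-\Unif_P\|_{\mathrm{TV}}^2
    \leq\frac12\Bigl(\frac23\Bigr)^k\log e(P).
  \]
\end{corollary}

Section \ref{se:hard} contains the proofs of Theorem \ref{th:billiard} and
Corollary \ref{cor:chain}.

\subsection{Sampling}

Here is our main result.

\begin{theorem}[Sampling in nearly optimal time]\label{th:sample}
  There is an algorithm which, given a poset $P$ with $n$ elements and
  $\varepsilon\in(0,1)$, runs in time
  \[
    O\bigl(n^2\log(n/\varepsilon)\bigr)
  \]
  and returns a linear extension whose law is within $\varepsilon$ of
  $\Unif_P$ in total variation.

  Conversely, consider an algorithm that learns $P$ by asking for the relation
  between pairs of elements, and that has accuracy $1/4$ for every $P$. Then
  on some poset it asks at least $n(n-1)/4$ questions on average.
\end{theorem}

The lower bound does not apply when the input graph is sparse and given as a
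list of edges. One can then skip the crossings that are not bounces. The
\emph{height} of $P$ is the largest size of a chain.

\begin{theorem}[Sparse posets]\label{th:sparse}
  Suppose that $P$ has height $h$, and that the input graph is given as a list
  of edges and has maximal degree at most $\Delta$, where $\Delta\geq1$. Then
  the accuracy $\varepsilon$ can be reached in expected time
  \[
    O\bigl(\Delta\,n^{4/3}h^{2/3}\log(n)\log(n/\varepsilon)\bigr).
  \]
\end{theorem}

For standard Young tableaux of a skew shape with $n$ cells and $O(\sqrt n)$
rows and columns, for instance, this is $n^{5/3}$ up to logarithms. We prove
Theorems \ref{th:sample} and \ref{th:sparse} in Section \ref{se:cost}.

\subsection{Counting}

The usual reduction from counting to sampling needs about $n^2$ samples. We
give another one, whose total cost is that of $O(n)$ samples.

\begin{theorem}[Counting in nearly cubic time]\label{th:count}
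  There is an algorithm which, given a poset $P$ with $n$ elements and
  $\varepsilon\in(0,1)$, runs in time
  \[
    O\bigl(\varepsilon^{-2}n^3\log(n/\varepsilon)\bigr)
  \]
  and returns a number $\hat e$ such that
  $\PP(|\hat e-e(P)|\leq\varepsilon\,e(P))\geq3/4$.
\end{theorem}

Its proof occupies Section \ref{se:count}.

\subsection{Structure of the paper}

\begin{itemize}
\item Section \ref{se:comments} discusses the origin of the ingredients and
  lists open problems.
\item Section \ref{se:smooth} treats smooth interactions by optimal transport.
\item Section \ref{se:hard} passes to the billiard and then to the crossing
  chain.
\item Section \ref{se:cost} bounds the cost of a step and proves the lower
  bound.
\item Section \ref{se:count} reduces counting to sampling.
\item Appendix \ref{ap:facts} states the classical results that we use.
\end{itemize}

\section{Additional comments and open problems}
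\label{se:comments}

\subsection{About the results and proofs}

The plan comes from \cite{BCL}: smear the initial condition, apply an entropy
decay that is blind to convex interactions, and test its optimality on the
center of mass. Here the smearing replaces a linear extension by the Gaussian
law on its chamber. It is undone exactly by the map $\ord$, so the coupling
step of \cite{BCL} is not needed.

Sampling by Hamiltonian motion with fresh Gaussian velocities is the hybrid
Monte Carlo method \cite{DKPR}. Pakman and Paninski \cite{PP} used harmonic
motion with reflections to sample Gaussian laws on polyhedra. Sharp rates in
$L^2$ for such dynamics under convexity are due to Cao, Lu and Wang
\cite{CLW,LW}, and to Eberle and L\"orler \cite{EL} for domains with boundary.
An $L^2$ bound is not enough for us. From a single chamber it gives of order
$\log e(P)$ steps, which leads back to a cubic cost.

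The idea of obtaining entropy decay for a kinetic equation by differentiating
the Wasserstein distance between the position marginal and equilibrium is not
ours. It is due to Lu \cite{Lu}, and it was adapted to randomized Hamiltonian
Monte Carlo with smooth potentials in \cite{MW,MSWW}. We quote these three
preprints from memory, and no proof below relies on them. Section
\ref{se:smooth} follows this idea, together with the transport computation of
Cordero-Erausquin \cite{CE}. We keep the term coming from strong convexity and
integrate against a cosine, which gives the optimal constant.

The fact that colliding equal masses on a line move like free particles up to
relabeling is classical \cite{Jepsen}. A gain of a factor $n$ from ballistic
motion was also found for hard rods on a circle \cite{KaKr}. Our main
observation is that relabeling still works when only the comparable pairs of an
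arbitrary poset collide, and that the domain is then still convex. The first
property bounds the number of events, the second bounds the number of steps.

In Section \ref{se:count}, the use of about $\sqrt n$ ratios of bounded
relative variance follows Lov\'asz and Vempala \cite{LV}, see also \cite{SVV}.
What we add is a way to realize all the intermediate laws as uniform linear
extensions of posets of size $O(n)$.

\subsection{Comparison with random adjacent transpositions}

Let $s_r$ be the involution that transposes the entries $r$ and $r+1$ of a
linear extension if they are incomparable, and does nothing otherwise. A
crossing between the $r$-th and $(r+1)$-th lowest segments acts as $s_r$. A
step of the crossing chain therefore applies a random word in
$s_1,\ldots,s_{n-1}$ whose law depends on neither $P$ nor $\sigma$. By
Corollary \ref{cor:chain}, one random word of length $O(n^2\log n)$ mixes every
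poset. With independent uniform letters, a length of order $n^3\log n$ is
necessary for the poset without relations \cite{Wilson}. For that poset no
word of length $o(n^2)$ can work, since a typical permutation has about
$n^2/4$ inversions.

\subsection{Open problems}

Our sampler is approximate, and we do not know whether exact sampling is
possible in nearly quadratic expected time. We do not know whether the
logarithm in Theorem \ref{th:sample} can be removed at fixed accuracy, or
whether the exponent $3$ in Theorem \ref{th:count} can be lowered. We expect,
but have not proved, that $n^{4/3}h^{2/3}$ in Theorem \ref{th:sparse} can be
replaced by $nh$ up to logarithms.

\section{Decay of entropy for smooth interactions}
\label{se:smooth}

This section proves Theorem \ref{th:smooth}. We use the same letter for a law
and for its Lebesgue density. The equation $\ddot X=-\nabla U(X)$ defines a
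smooth flow $(\Phi_t)_{t\in\R}$ on pairs $(x,v)$. It preserves the Lebesgue
measure and the energy $U(x)+|v|^2/2$, hence also $\mu\otimes\gamma$.

\subsection{Regular initial laws}

Call a probability density $g$ with respect to $\mu\otimes\gamma$
\emph{regular} if it is smooth, positive, and constant outside a compact set.
Assume for now that $(X_0,\dot X_0)$ has a regular density $g$. The density at
time $t$ is $g\circ\Phi_{-t}$. It is constant outside a compact sublevel set
of the energy that does not depend on $t$.

Let $\rho_t$ be the law of $X_t$. Let $u_t(x)$ and $\Theta_t(x)$ be the mean
and the covariance matrix of $\dot X_t$ given $X_t=x$. These functions are
smooth in $(t,x)$, with $\rho>0$ and $\Theta$ positive definite. For $x$
outside a fixed compact set, $\rho_t/\mu$ is constant, $u_t=0$ and
$\Theta_t=I_n$. The Lebesgue density $f_t$ of $(X_t,\dot X_t)$ solves
$\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0$. Integrating in $v$
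against $1$ and against $v$ gives
\begin{equation}\label{eq:euler}
  \partial_t\rho+\dv(\rho u)=0,
  \qquad
  \rho\,\bigl(\partial_tu+(u\cdot\nabla)u\bigr)=-\dv(\rho\Theta)-\rho\nabla U.
\end{equation}
Set
\[
  H_0=\Ent(f_0\mid\mu\otimes\gamma),\qquad
  E(t)=\Ent(\rho_t\mid\mu),\qquad
  w(t)=\tfrac12\mathrm W_2(\rho_t,\mu)^2.
\]
The functions $E$ and $w$ are continuous. Since the flow preserves
$\mu\otimes\gamma$, we have $\Ent(f_t\mid\mu\otimes\gamma)=H_0$ for all $t$.
The chain rule and the Gaussian bound in Lemma \ref{le:entropy} then give
\begin{equation}\label{eq:velocity}
  \int\bigl(|u_t|^2+\Tr\Theta_t-n-\log\det\Theta_t\bigr)\,\dd\rho_t
  \leq2\bigl(H_0-E(t)\bigr).
\end{equation}

\begin{lemma}[Differential inequality]\label{le:ode}
  For a regular initial density, $w''+w\leq2H_0-3E$ on $\R$ in the sense of
  distributions.
\end{lemma}

\begin{proof}
  Fix $t$ and drop it from the notation $\rho_t,u_t,\Theta_t$. Let
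  $T=\nabla\varphi$ be the optimal map from $\rho$ to $\mu$, and let $G$ be
  the density of the absolutely continuous part of the Hessian of $\varphi$,
  as in Lemma \ref{le:brenier}.

  \emph{An upper support function.} Let $\Xi_s$ be the flow of the compactly
  supported field $u_s$, with $\Xi_t(x)=x$. By the first equation in
  \eqref{eq:euler}, $\Xi_s$ maps $\rho$ to $\rho_s$. Hence the smooth function
  \[
    \bar w(s)=\frac12\int|\Xi_s(x)-T(x)|^2\,\dd\rho
  \]
  satisfies $\bar w\geq w$ and $\bar w(t)=w(t)$. By the second equation in
  \eqref{eq:euler},
  \begin{equation}\label{eq:second}
    \bar w''(t)=\int|u|^2\,\dd\rho
    -\int(x-T)\cdot\dv(\rho\Theta)\,\dd x
    -\int(x-T)\cdot\nabla U\,\dd\rho.
  \end{equation}
  These integrals converge, because $x-T\in L^2(\rho)$ while $\nabla U$ and
  $\dv(\rho\Theta)/\rho$ grow at most linearly.

  \emph{The pressure term.} Let $\chi_R\geq0$ be smooth compactly supported
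  functions that increase to $1$, with $\|\nabla\chi_R\|_\infty\to0$. The
  singular part of the Hessian of $\varphi$ is positive semidefinite, and so
  is $\Theta$. An integration by parts therefore gives
  \[
    -\int(x-T)\cdot\dv(\chi_R\rho\Theta)\,\dd x
    \leq\int\chi_R\bigl(\Tr\Theta-\Tr(G\Theta)\bigr)\,\dd\rho.
  \]
  Let $R\to\infty$, using dominated convergence on the left and monotone
  convergence for each term on the right. We find that $\Tr(G\Theta)$ is
  integrable and that
  \begin{equation}\label{eq:pressure}
    -\int(x-T)\cdot\dv(\rho\Theta)\,\dd x
    \leq\int\bigl(\Tr\Theta-\Tr(G\Theta)\bigr)\,\dd\rho.
  \end{equation}

  \emph{The force term.} The equation $\rho=\mu(T)\det G$ reads
  $\log(\rho/\mu)=U(x)-U(T)+\log\det G$. In particular $\log\det G$ is
  integrable. Since $\nabla^2U\geq I_n$, we have
  $U(x)-U(T)\leq\nabla U(x)\cdot(x-T)-\frac12|x-T|^2$. Integrating against
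  $\rho$ yields
  \begin{equation}\label{eq:force}
    -\int(x-T)\cdot\nabla U\,\dd\rho\leq-E(t)-w(t)+\int\log\det G\,\dd\rho.
  \end{equation}

  \emph{Conclusion.} The eigenvalues of $G\Theta$ are positive, and
  $\log\lambda\leq\lambda-1$, so that
  \[
    \log\det G-\Tr(G\Theta)\leq-n-\log\det\Theta.
  \]
  Combining this with \eqref{eq:second}, \eqref{eq:pressure},
  \eqref{eq:force} and \eqref{eq:velocity}, we obtain
  \[
    \bar w''(t)+w(t)\leq-E(t)+2\bigl(H_0-E(t)\bigr)=2H_0-3E(t).
  \]
  Choose $F\in\mathcal C^2(\R)$ with $F''=2H_0-3E-w$. At every point, the
  continuous function $w-F$ is touched from above by a $\mathcal C^2$ function
  whose second derivative at that point is nonpositive. Consequently, for
  $\delta>0$ and $\ell$ affine, $s\mapsto w(s)-F(s)-\delta s^2-\ell(s)$ has no
  local minimum. Thus $w(s)-F(s)-\delta s^2$ lies above its chords. Letting
  $\delta\to0$ shows that $w-F$ is concave, which is the claim.
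\end{proof}

\subsection{Proof of Theorem \ref{th:smooth}}

Every smooth function $\phi\geq0$ satisfies
\[
  \int_{-\pi/2}^{\pi/2}(\phi''+\phi)(t)\cos t\,\dd t
  =\phi(\pi/2)+\phi(-\pi/2)\geq0.
\]
Apply this to mollifications of $w$ and use Lemma \ref{le:ode}. In the limit,
\begin{equation}\label{eq:twosided}
  \int_{-\pi/2}^{\pi/2}E(t)\cos t\,\dd t\leq\frac43H_0.
\end{equation}

Now let $g$ be any density of finite entropy. It is the limit in
$L^1(\mu\otimes\gamma)$ of regular densities whose entropies converge to that
of $g$. To see this, first truncate $g$ between $1/k$ and $k$. Then
approximate the result almost everywhere by smooth functions with the same
bounds that are constant outside a compact set, and normalize. Dominated
convergence applies at each stage. For every $t$ the corresponding laws of
$X_t$ converge in total variation. By lower semicontinuity and Fatou's lemma,
\eqref{eq:twosided} holds for $g$.

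Finally take the initial law $\nu\otimes\gamma$, for which
$H_0=\Ent(\nu\mid\mu)$. It is invariant under $v\mapsto-v$, so $E$ is even,
and the theorem follows from \eqref{eq:twosided}. \qed

\section{Decay of entropy for the billiard and the crossing chain}
\label{se:hard}

We prove Theorem \ref{th:billiard} by approximating the walls with a smooth
repulsion, and then deduce Corollary \ref{cor:chain}.

\subsection{Soft walls}

Fix a smooth convex function $\psi$ on $\R$ with bounded second derivative,
which vanishes on $[0,\infty)$ and is positive on $(-\infty,0)$. For
$\delta>0$ set
\[
  U_\delta(x)=\frac{|x|^2}2+\sum_{a\prec b}\psi\Bigl(\frac{x_b-x_a}\delta\Bigr).
\]
This potential satisfies the assumptions of Theorem \ref{th:smooth}. Let
$X^\delta$ solve $\ddot X^\delta=-\nabla U_\delta(X^\delta)$ with the same
initial condition $(x,v)$ as the billiard $X$.

\begin{lemma}[Hard wall limit]\label{le:hard}
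  If $(x,v)\in K_P\times\R^n$ is generic, then $X^\delta_t\to X_t$ as
  $\delta\to0$, for every $t\in[0,\pi/2]$.
\end{lemma}

\begin{proof}
  Conservation of energy gives $|\dot X^\delta_t|^2\leq|x|^2+|v|^2$, so the
  paths are uniformly Lipschitz. It is therefore enough to show that positions
  and velocities converge at all times other than the finitely many bounces.
  The two paths agree until the first bounce, and we proceed by induction on
  the bounces.

  Consider a bounce at time $t_1$ between $a\prec b$, and assume convergence
  at some time $t_0<t_1$ later than all earlier bounces. At time $t_1$, the
  function $X^b-X^a$ vanishes with left derivative $-c<0$. By genericity, all
  the other inequalities defining $K_P$ are strict on $[t_0,t_1]$. Inside
  $K_P$ both paths solve the same linear equation. So for small $\delta$, the
  path $X^\delta$ first leaves $K_P$ through the wall $\{x_a=x_b\}$, at a time
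  $t_1^\delta\to t_1$, and its position and velocity then converge to those of
  $X$ just before the bounce.

  By the Lipschitz bound, only the term $(a,b)$ of the repulsion acts during a
  time interval after $t_1^\delta$ whose length does not depend on $\delta$.
  On this interval, the sum of the coordinates $a$ and $b$ moves freely, as do
  the other coordinates. The difference $r=X^{\delta,b}-X^{\delta,a}$ solves
  $\ddot r=-r-\frac2\delta\psi'(r/\delta)$. The rescaled function
  $R(s)=r(t_1^\delta+\delta s)/\delta$ satisfies
  \[
    R''=-\delta^2R-2\psi'(R),\qquad R(0)=0,\qquad R'(0)\to-c.
  \]
  The limiting equation conserves $\frac12R'^2+2\psi(R)$. Since $\psi'<0$ on
  $(-\infty,0)$ and $\psi(-\infty)=\infty$, its solution turns around and
  crosses $0$ again in finite time, with speed $c$. By continuous dependence,
  $r$ returns to $0$ after a time $O(\delta)$. The quantity
  $\frac12\dot r^2+\frac12r^2+2\psi(r/\delta)$ is conserved, so $\dot r$ has
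  then been exactly reversed.

  Thus $X^\delta$ reenters $K_P$ with a position and a velocity that converge
  to those of $X$ just after the bounce. Under the linear equation $r$ now
  stays positive for a time $\pi$, and the convergence persists until the next
  bounce.
\end{proof}

\subsection{Proof of Theorem \ref{th:billiard}}

Let $\mu_\delta$ have density proportional to $\mathrm e^{-U_\delta}$. By
dominated convergence, $\mu_\delta\to\mu_P$ in total variation. Moreover
$\mu_\delta(\,\cdot\mid K_P)=\mu_P$, so that
\[
  \Ent(\nu\mid\mu_\delta)=\Ent(\nu\mid\mu_P)-\log\mu_\delta(K_P)
  \longrightarrow\Ent(\nu\mid\mu_P).
\]
Since $\nu$ is absolutely continuous, the initial condition is almost surely
generic. By Lemma \ref{le:hard}, $\Law(X^\delta_t)\to\Law(X_t)$ weakly for
each $t$. Theorem \ref{th:smooth} for $U_\delta$, the joint lower
semicontinuity of relative entropy, and Fatou's lemma now give
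\eqref{eq:billiard}.

We turn to the case of equality. Let $\nu_\theta$ be the translate of $\mu_P$
by $(\theta,\ldots,\theta)$. The cone $K_P$ is invariant under this
translation. Hence $\sum_ax_a$ has law $\mathcal N(0,n)$ under $\mu_P$, and
\[
  \frac{\dd\nu_\theta}{\dd\mu_P}
  =\exp\Bigl(\theta\sum_ax_a-\frac{n\theta^2}2\Bigr),
  \qquad
  \Ent(\nu_\theta\mid\mu_P)=\frac{n\theta^2}2.
\]
For $\nu=\mu_P$, \eqref{eq:billiard} shows that $X_t\sim\mu_P$ for almost
every $t$. Adding $\theta$ to all the $x_i$ adds $\theta\cos t$ to all the
curves \eqref{eq:free} and changes no crossing. So for $\nu=\nu_\theta$ we have
$X_t\sim\nu_{\theta\cos t}$ for almost every $t$, and equality follows from
$\int_0^{\pi/2}\cos^3t\,\dd t=2/3$. \qed

\subsection{Proof of Corollary \ref{cor:chain}}
\label{ss:chain}

Write $\xi=\sin\tau$, so that $\tau$ has density $\cos t$ on $[0,\pi/2]$. The
curves \eqref{eq:free} satisfy $z(0)=x$, $z(\tau)=y$, and
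\[
  z(t)\sin\tau=x\sin(\tau-t)+y\sin t.
\]
Thus $z(t)$ is a positive multiple of $(1-s)x+sy$, where $s$ increases from
$0$ to $1$ as $t$ goes from $0$ to $\tau$. The segments and the free curves
therefore have the same crossings in the same order.

After the labeling by $\sigma$, the positions indexed by the labels have law
$\gamma(\,\cdot\mid C_\sigma)$, and the velocities are independent of them with
law $\gamma$. Let $X$ be the billiard started from $\nu\otimes\gamma$, where
$\nu=\sum_\sigma\eta(\sigma)\gamma(\,\cdot\mid C_\sigma)$. We have shown that
\[
  \eta Q=\int_0^{\pi/2}\Law(\ord X_t)\cos t\,\dd t.
\]
The density $\dd\nu/\dd\mu_P$ equals $e(P)\eta(\sigma)$ on $C_\sigma$, so that
$\Ent(\nu\mid\mu_P)=\Ent(\eta\mid\Unif_P)$. By convexity, contraction under the
map $\ord$, and Theorem \ref{th:billiard},
\[
  \Ent(\eta Q\mid\Unif_P)
  \leq\int_0^{\pi/2}\Ent(\Law(X_t)\mid\mu_P)\cos t\,\dd t
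  \leq\frac23\,\Ent(\eta\mid\Unif_P).
\]
The last assertion follows from $\Ent(\delta_\sigma\mid\Unif_P)=\log e(P)$ and
Pinsker's inequality. \qed

\section{The cost of sampling}
\label{se:cost}

In this section we prove Theorems \ref{th:sample} and \ref{th:sparse}.

\subsection{Computing one step}

Two labels that meet are adjacent in the current linear extension. If they are
comparable, no element lies between them in $P$, so they are joined by an edge
of the input graph. We may therefore test for an edge at each crossing, and the
transitive closure is never needed.

The operations attached to two crossings commute when the two pairs of segments
are disjoint. So the crossings can be treated in any order that respects their
order along each segment. Two segments $i,j$ cross exactly when $x_i-x_j$ and
$y_i-y_j$ have opposite signs. Given these signs, the order in which $i$
crosses $j$ and $l$ is determined by the sign of
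\[
  D_{ijl}=(x_i-x_j)(y_i-y_l)-(x_i-x_l)(y_i-y_j).
\]
Hence a step depends on $(x,y)$ only through the signs of the numbers
$x_i-x_j$, $y_i-y_j$ and $D_{ijl}$, with $i,j,l$ distinct.

\begin{lemma}[Finite precision]\label{le:round}
  There is an absolute constant $c>0$ such that, for $\theta\in(0,1)$ and
  outside an event of probability $O(n^3\theta)$, none of these signs changes
  when each $x_i$ and $y_i$ is perturbed by at most $c\theta^4$.
\end{lemma}

\begin{proof}
  Both $x$ and $y$ have law $\gamma$. Outside an event of probability
  $O(n^2\theta)$, their coordinates are at most $1/\theta$ in absolute value,
  all the $|x_i-x_j|$ and $|y_i-y_j|$ exceed $\theta$, and $\xi>\theta$. Given
  $x$ and $\xi$, the variable
  \[
    D_{ijl}=\xi\bigl((x_i-x_j)(v_i-v_l)-(x_i-x_l)(v_i-v_j)\bigr)
  \]
  is a centered Gaussian of variance at least $\xi^2(x_i-x_j)^2$. So outside a
  further event of probability $O(n^3\theta)$, all the $|D_{ijl}|$ exceed
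  $\theta^3$. The perturbation changes each $D_{ijl}$ by $O(c\theta^3)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sample}}

\emph{Upper bound.} Build the adjacency table of the input graph and find a
linear extension by topological sorting, in time $O(n^2)$. Then run
\[
  k=\Bigl\lceil\frac{\log(2\varepsilon^{-2}n\log n)}{\log(3/2)}\Bigr\rceil
  =O(\log(n/\varepsilon))
\]
steps of the crossing chain. By Corollary \ref{cor:chain}, the exact chain is
then within $\varepsilon/2$ of $\Unif_P$. We use rounded endpoints, as in Lemma
\ref{le:round}, with $\theta$ a small multiple of $\varepsilon/(kn^5)$. These
have $O(\log(n/\varepsilon))$ bits. We skip a step if an endpoint overflows or
if a degeneracy is met. With probability at least $1-\varepsilon/2$, all $k$
steps agree with those of the exact chain.

It remains to perform a step in time $O(n^2)$. The arrangement of $n$ lines in
the plane, which includes the ordered list of the crossings on each line, can
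be computed in time $O(n^2)$ \cite{CGL,EOS}. The only arithmetic involved is
the evaluation of polynomials of bounded degree in the coefficients. Keep the
crossings with abscissa in $(0,1)$, and draw an arrow from each one to the next
on each of its two segments. Treat the crossings in a topological order of this
acyclic graph, which has size $O(n^2)$. Each crossing takes constant time.

\emph{Lower bound.} Let $P_0$ be the poset without relations, and let $P_{ab}$
have the single relation $a\prec b$. Fix the random bits and run the algorithm
on $P_0$. If it does not ask about $\{a,b\}$, then it returns the same output
on $P_{ab}$ and on $P_{ba}$, and this output fails to be a linear extension of
at least one of them. If $q$ is the mean number of questions on $P_0$, it
follows that
\[
  \binom n2-q
  \leq\sum_{a\neq b}\PP(\text{the output on $P_{ab}$ is not a linear extension})
  \leq\frac{n(n-1)}4.
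\]
Hence $q\geq n(n-1)/4$. \qed

\subsection{Proof of Theorem \ref{th:sparse}}

\begin{lemma}[Number of bounces]\label{le:bounces}
  If $P$ has height $h$, then from any linear extension the expected number of
  bounces in one step is at most $3n^{4/3}h^{2/3}$.
\end{lemma}

\begin{proof}
  Let $\tau$ be as in Section \ref{ss:chain}. Since
  $z(t)=(x+v\tan t)\cos t$, we may replace the segments by the lines
  $s\mapsto x_i+sv_i$, for $0\leq s\leq\tan\tau$. Let $\ell(a)\leq h$ be the
  largest size of a chain with top element $a$, let $i(a)$ be the line that
  currently carries $a$, and set
  \[
    \Psi=\sum_a\ell(a)\,v_{i(a)}.
  \]
  Just before a bounce between $a\prec b$, the label $a$ is below $b$ and is
  catching up with it, so $v_{i(a)}>v_{i(b)}$. As $\ell(b)\geq\ell(a)+1$, the
  bounce increases $\Psi$ by at least the difference of the two slopes. We
  always have $|\Psi|\leq h\sum_i|v_i|$. So for $\lambda>0$, the expected
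  number of bounces with a slope difference larger than $\lambda$ is at most
  $2hn/\lambda$.

  If the lines $i$ and $j$ cross and $|v_i-v_j|\leq\lambda$, then
  $|x_i-x_j|\leq\lambda\tan\tau$. The density of $\mathcal N(0,2)$ is less than
  $1/2$ and $\E\tan\tau=1$, so this has probability at most $\lambda^2$. The
  expected number of bounces is thus at most $2hn/\lambda+n^2\lambda^2$. Take
  $\lambda=(h/n)^{1/3}$.
\end{proof}

We run the same $k$ rounded steps as above, but we only visit the bounces.
Store the edges of the input graph in a heap, ordered by the abscissa of the
future crossing, if there is one, of the segments carrying their endpoints. The
top of the heap is the next bounce, and a bounce changes at most $2\Delta$
keys. A step with $N$ bounces therefore costs $O((n+N)\Delta\log n)$, including
the construction of the heap and the sorting of $x$ and $y$. Rounding changes a
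step with probability $O(n^{-2})$, and $N\leq n^2$, so it adds $O(1)$ to
$\E N$. Lemma \ref{le:bounces} completes the proof. \qed

\section{From sampling to counting}
\label{se:count}

We now prove Theorem \ref{th:count}. We cut the poset into a lower and an upper
half, pull the halves apart with two auxiliary chains, and repeat inside each
half.

\subsection{Separating two halves}

Let $S$ be a poset with $m\geq2$ elements. Partition it into nonempty sets $A$
and $B$ such that no element of $B$ is below an element of $A$. For integers
$k,l\geq0$, let $S_{k,l}$ be obtained by adding a chain of $k$ new elements
above all of $A$, and a chain of $l$ new elements below all of $B$, with no
other new relation. Set $q=\lceil\sqrt{2m}\rceil$, $\kappa=q^2$, and
\begin{equation}\label{eq:J}
  J=\frac{(\kappa!)^2}{(m+2\kappa)!}\sum_{i,j=0}^\kappa
  \binom{|A|-1+i}i\binom{|B|-1+j}j\binom{2\kappa-i-j}{\kappa-i}.
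\end{equation}

\begin{lemma}[A short product formula]\label{le:product}
  There are nonnegative random variables $Y_0,\ldots,Y_{2q}$ such that
  \[
    \frac{e(A)e(B)}{e(S)}=\frac1{m!\,J}\prod_{i=0}^{2q}\E Y_i
    \qquad\text{and}\qquad
    \E Y_i^2\leq\mathrm e^5(\E Y_i)^2.
  \]
  Each $Y_i$ is computed in time $O(m)$ from a uniform linear extension of some
  $S_{k,l}$ with $k,l\leq\kappa$.
\end{lemma}

\begin{proof}
  Recall the order polytope
  $\mathcal O(S)=\{x\in[0,1]^S:x_a\leq x_b\text{ if }a\prec b\}$ of
  \cite{Stanley}. It is made of $e(S)$ simplices of volume $1/m!$. A uniform
  point of it is obtained by assigning the order statistics of $m$ independent
  uniform variables along a uniform linear extension. On $\mathcal O(S)$
  define the nonnegative concave functions $f=1-\max_{a\in A}x_a$ and
  $g=\min_{b\in B}x_b$, and set
  \[
    Z(k,l)=\int_{\mathcal O(S)}f^kg^l\,\dd x.
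  \]
  In particular $Z(0,0)=e(S)/m!$. Let $\PP_{k,l}$ be the uniform law on
  $\mathcal O(S_{k,l})$. Integrating out the two new chains produces the factor
  $f^kg^l/(k!\,l!)$. So under $\PP_{k,l}$, the coordinates in $S$ have density
  $f^kg^l/Z(k,l)$.

  \emph{Lengthening a chain.} Let $\sigma$ be the linear extension of $S_{k,l}$
  induced by a point of law $\PP_{k,l}$. Let $r$ be the position in $\sigma$ of
  the first element of $B$, and let $N=m+k+l$. Given $\sigma$, the variable $g$
  is the $r$-th order statistic of $N$ uniform variables. Hence, for $j\geq1$,
  \[
    Y:=\E_{k,l}[g^j\mid\sigma]=\prod_{i=0}^{j-1}\frac{r+i}{N+1+i},
    \qquad
    \E Y=\frac{Z(k,l+j)}{Z(k,l)},
    \qquad
    \E Y^2\leq\frac{Z(k,l+2j)}{Z(k,l)}.
  \]
  Apply Lemma \ref{le:moments} to the log-concave density proportional to $f^k$
  on $\mathcal O(S)$. It shows that $l\mapsto Z(k,l)/l!$ is log-concave, and so
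  \[
    \frac{\E Y^2}{(\E Y)^2}\leq\frac{(l+2j)!\,l!}{((l+j)!)^2}
    =\prod_{i=1}^j\Bigl(1+\frac j{l+i}\Bigr)
    \leq\exp\Bigl(\frac{j^2}{l+1}\Bigr).
  \]
  When $l=d^2$ and $l+j=(d+1)^2$, this is at most $\mathrm e^5$, because
  $(2d+1)^2\leq5(d^2+1)$. The same argument lengthens the other chain, with $f$
  in place of $g$ and with $r$ the position of the last element of $A$ counted
  from the end. We move $l$, and then $k$, through the squares
  $0,1,4,\ldots,\kappa$. This gives $Y_1,\ldots,Y_{2q}$ with
  \begin{equation}\label{eq:telescope}
    \prod_{i=1}^{2q}\E Y_i=\frac{Z(\kappa,\kappa)}{Z(0,0)}
    =\frac{m!\,Z(\kappa,\kappa)}{e(S)}.
  \end{equation}

  \emph{The last factor.} Under $\PP_{\kappa,\kappa}$, let $Y_0$ be the
  indicator that all of $A$ comes before all of $B$. Fix the coordinates in
  $B$. The set of admissible $(x_a)_{a\in A}$ is stable under multiplication by
  any factor in $[0,1]$, because no element of $B$ is below an element of $A$.
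  So, given also the direction of this vector, its maximum $\alpha=1-f$ has a
  density proportional to $\alpha^{|A|-1}(1-\alpha)^\kappa$ on an interval
  starting at $0$. It is therefore stochastically dominated by a
  $\mathrm{Beta}(|A|,\kappa+1)$ variable, and
  $\E_{\kappa,\kappa}[1-f]\leq|A|/\kappa$. By symmetry,
  $\E_{\kappa,\kappa}[1-g]\leq|B|/\kappa$. Markov's inequality gives
  \[
    \PP(Y_0=0)=\PP_{\kappa,\kappa}\bigl((1-f)+(1-g)\geq1\bigr)
    \leq\frac m\kappa\leq\frac12,
  \]
  so that $\E Y_0^2\leq2(\E Y_0)^2$.

  The part of $\mathcal O(S)$ where $Y_0=1$ consists of $e(A)e(B)$ simplices.
  On each of them the integral of $f^\kappa g^\kappa$ equals, with
  $\alpha=1-f$ and $\beta=1-g$,
  \[
    \int_{\alpha,\beta\geq0,\ \alpha+\beta\leq1}
    \frac{\alpha^{|A|-1}}{(|A|-1)!}\,\frac{\beta^{|B|-1}}{(|B|-1)!}\,
    (1-\alpha)^\kappa(1-\beta)^\kappa\,\dd\alpha\,\dd\beta.
  \]
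  Put $\zeta=1-\alpha-\beta$, expand $(\zeta+\beta)^\kappa(\zeta+\alpha)^\kappa$,
  and use the Dirichlet integral
  $\int\alpha^{p_1}\beta^{p_2}\zeta^{p_3}=p_1!\,p_2!\,p_3!/(p_1+p_2+p_3+2)!$.
  The result is the number $J$ of \eqref{eq:J}. Hence
  $\E Y_0=e(A)e(B)J/Z(\kappa,\kappa)$. Multiplying by \eqref{eq:telescope}
  proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th:count}}

Fix a linear extension of $P$. Cut this list into two halves whose sizes differ
by at most one, and continue until only singletons remain. Let $\mathcal T$ be
the family of the pieces $S$ of size at least two, including $P$, each with its
induced order and its halves $A_S,B_S$. Each piece is an interval of the list,
so its order is generated by the induced subgraph of the input graph. At depth
$d$ there are at most $2^d$ pieces in $\mathcal T$, each of size at most
$2n/2^d$. Therefore
\begin{equation}\label{eq:sizes}
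  \sum_{S\in\mathcal T}|S|^{3/2}=O(n^{3/2}).
\end{equation}
By telescoping,
\[
  R:=\frac1{e(P)}=\prod_{S\in\mathcal T}\frac{e(A_S)e(B_S)}{e(S)}.
\]
Expand each factor by Lemma \ref{le:product}. Replace each of its
$O(|S|^{1/2})$ expectations by the average of
\[
  N_S=\bigl\lceil C\varepsilon^{-2}n^{3/2}/|S|\bigr\rceil
\]
samples, all samples being independent. Call the result $\hat R$, and return
$\hat e=1/\hat R$, or any value if $\hat R=0$.

\emph{Accuracy.} With exact samples, $\E\hat R=R$. By \eqref{eq:sizes}, if the
absolute constant $C$ is large enough,
\[
  \frac{\E\hat R^2}{R^2}
  \leq\exp\Bigl(\sum_{S\in\mathcal T}\frac{O(|S|^{1/2})}{N_S}\Bigr)
  \leq1+\frac{\varepsilon^2}{100}.
\]
By Chebyshev's inequality, $|\hat R/R-1|\leq\varepsilon/3$ with probability at
least $0.91$, and then $|\hat e/e(P)-1|\leq\varepsilon/2$. The total number $M$
of samples is polynomial in $n/\varepsilon$. We draw each of them by Theorem
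\ref{th:sample} with accuracy $1/(10M)$, which lowers the probability of
success by at most $0.1$. The estimator involves only polynomially many sums,
products and quotients of nonnegative numbers, in expressions of polynomial
size. Floating point numbers with $O(\log(n/\varepsilon))$ bits thus keep the
relative rounding error below $\varepsilon/4$.

\emph{Running time.} The posets $S_{k,l}$ have $O(|S|)$ elements, so a sample
attached to $S$ costs $O(|S|^2\log(n/\varepsilon))$. The constant \eqref{eq:J}
costs $O(|S|^2)$. Using \eqref{eq:sizes} again, the total is
\[
  \sum_{S\in\mathcal T}O\bigl(|S|^{1/2}N_S\,|S|^2\log(n/\varepsilon)\bigr)
  =O\Bigl(\varepsilon^{-2}n^{3/2}\log(n/\varepsilon)
  \sum_{S\in\mathcal T}|S|^{3/2}\Bigr)
  =O\bigl(\varepsilon^{-2}n^3\log(n/\varepsilon)\bigr).
\]
This completes the proof. \qed

\appendix

\section{Entropy, transport, and log-concavity}
\label{ap:facts}

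\begin{lemma}[Relative entropy, see \cite{CT,DE}]\label{le:entropy}
  The map $(\nu,\mu)\mapsto\Ent(\nu\mid\mu)$ is convex and jointly lower
  semicontinuous for weak convergence. It does not increase when the same
  measurable map is applied to both laws. Moreover:
  \begin{itemize}
  \item (Pinsker's inequality)
    $2\|\nu-\mu\|_{\mathrm{TV}}^2\leq\Ent(\nu\mid\mu)$.
  \item (Chain rule) If $(X,V)$ has law $f$, then
    \[
      \Ent(f\mid\mu\otimes\gamma)
      =\Ent(\Law(X)\mid\mu)+\E\,\Ent(\Law(V\mid X)\mid\gamma).
    \]
  \item (Gaussian bound) If $\nu$ has mean $u$ and covariance matrix $\Theta$,
    then
    \[
      2\Ent(\nu\mid\gamma)\geq|u|^2+\Tr\Theta-n-\log\det\Theta.
    \]
  \end{itemize}
\end{lemma}

The last inequality expresses that Gaussian laws maximize the differential
entropy at fixed covariance.

\begin{lemma}[Brenier, McCann, see {\cite[Th.~2.12 and 4.8]{Villani}}]
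  \label{le:brenier}
  Let $\rho$ and $\mu$ be positive probability densities on $\R^n$ with finite
  second moments. There is a convex function $\varphi:\R^n\to\R$ such that
  $T=\nabla\varphi$ maps $\rho$ to $\mu$ and
  $\int|x-T|^2\,\dd\rho=\mathrm W_2(\rho,\mu)^2$. The distributional Hessian of
  $\varphi$ is a measure with values in positive semidefinite matrices. The
  density $G$ of its absolutely continuous part satisfies
  $\rho=\mu(T)\det G$ almost everywhere.
\end{lemma}

\begin{lemma}[Normalized moments]\label{le:moments}
  Let $X$ have a log-concave density on a convex body, and let $g$ be
  continuous and concave on this body and positive in its interior. Then the
  sequence $(\E[g(X)^l]/l!)_{l\geq0}$ is log-concave.
\end{lemma}

\begin{proof}
  The set $\{(x,t):g(x)>t\}$ is convex. By Pr\'ekopa's theorem on marginals
  \cite{Prekopa}, the function $F(t)=\PP(g(X)>t)$ is log-concave. For an
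  integrable log-concave $F$ on $(0,\infty)$, the function
  $p\mapsto\Gamma(p)^{-1}\int_0^\infty t^{p-1}F(t)\,\dd t$ is log-concave on
  $(0,\infty)$, see \cite{BMP,Borell}. Here it equals
  $\E[g(X)^p]/\Gamma(p+1)$, which is continuous at $p=0$.
\end{proof}

\end{document}
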